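\documentclass[10pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\newtheorem{mtheorem}{Theorem}
\newtheorem{mcorollary}[mtheorem]{Corollary}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[lemma]{Definition}
\numberwithin{equation}{section}
\def\cC{\mathcal C}\def\cF{\mathcal F}\def\cN{\mathcal N}\def\cO{\mathcal O}
\def\cU{\mathcal U}\def\cV{\mathcal V}\def\cW{\mathcal W}
\def\sP{\mathsf P}\def\loc{\mathrm{loc}}\def\eps{\varepsilon}

\begin{document}

\title[Nonhyperbolic homoclinic classes]{Nonhyperbolic homoclinic classes:\\ Coexistence of indices}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider a homoclinic class of a $C^1$-generic diffeomorphism with a dominated splitting $E\oplus F$. We prove that either $E$ is uniformly contracted or the class contains a periodic point whose stable dimension is less than $\dim E$. The class need not be isolated, and the diffeomorphism need not be far from any bifurcation.

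Thus a zero Lyapunov exponent along a dominated line bundle forces contracting and expanding periodic orbits to coexist inside the class. Every nonhyperbolic homoclinic class has a robust heterodimensional cycle or generates homoclinic tangencies. Far from tangencies, a class contains every index allowed by its partially hyperbolic splitting.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

A homoclinic class may fail to be hyperbolic for a simple reason: one of its periodic orbits contracts a direction that another one expands. Much of nonhyperbolic ergodic theory starts from this coexistence. It produces ergodic measures with a zero exponent \cite{GIKN,DG}, even robustly and with positive entropy \cite{BBD}. D\'iaz, Gelfert, and Rams \cite{DGR} turned it into axioms for step skew-products, under which every nonhyperbolic ergodic measure is approximated by contracting and by expanding horseshoes; see \cite{YZ} for diffeomorphisms. We show that for generic homoclinic classes the coexistence does not have to be assumed. It is the only way in which a dominated splitting can fail to be uniform.

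Let $M$ be a closed manifold. \emph{Generic} refers to a residual subset of $\mathrm{Diff}^1(M)$. The \emph{index} of a hyperbolic periodic point $p$ is its stable dimension. Its \emph{homoclinic class} $H(p)$ is the closure of the transverse intersections of the stable and unstable manifolds of its orbit. An invariant splitting $E\oplus F$ is \emph{dominated} if for some $n$ we have $2|Df^nv|\le|Df^nw|$ for all unit vectors $v\in E_x$, $w\in F_x$.

\begin{mtheorem}\label{t.main}
Let $f$ be generic and let $H$ be a homoclinic class of $f$ with a dominated splitting $T_HM=E\oplus F$. Then either $E$ is uniformly contracted, or $H$ contains a periodic point of index less than $\dim E$.
\end{mtheorem}

For an isolated class this follows from the ergodic closing lemma \cite{Ma82}: one creates a periodic orbit of smaller index near the class, and it has to belong to the class. Without isolation, a periodic orbit may leave the class at the moment its index changes. Wang \cite{Wa} proved that if $E$ is not contracted then $H$ contains periodic orbits with an arbitrarily weak exponent, and Cheng, Crovisier, Gan, Wang, and Yang \cite{CCGWY} obtained a nonhyperbolic ergodic measure in $H$. Bonatti, Crovisier, D\'iaz, and Gourmelon \cite{BCDG} changed the index inside the class when the weak direction is not separated from the rest of $E$ by domination. The remaining case is a dominated splitting $E=E^s\oplus E^c$ with $\dim E^c=1$. It was settled on surfaces by Pujals and Sambarino \cite{PS}, and for partially hyperbolic quasi-attractors with one-dimensional center by Crovisier and Pujals \cite{CP}. In Theorem~\ref{t.main} the class may be of saddle type and nothing is assumed about $F$.

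The first consequence concerns zero exponents.

\begin{mcorollary}\label{c.zero}
Let $f$ be generic and let $H$ be a homoclinic class with a dominated splitting $E'\oplus E^c\oplus F$, $\dim E^c=1$. The following are equivalent.
\begin{enumerate}
\item Some invariant measure on $H$ has zero exponent along $E^c$.
\item $H$ contains periodic points of indices $\dim E'$ and $\dim E'+1$.
\item $H$ contains a compact invariant set of positive topological entropy at every point of which the exponent along $E^c$ is zero.
\end{enumerate}
\end{mcorollary}

The implication from (2) to (3) is due to Bochi, Bonatti, and D\'iaz \cite{BBD}. The new one is from (1) to (2).

Palis \cite{Pa} proposed homoclinic tangencies and heterodimensional cycles as the obstructions to hyperbolicity, and Bonatti and D\'iaz \cite{BD} proposed robust cycles; see the surveys \cite{Bo,Cr14}. The local form of this problem asks for the obstruction in each nonhyperbolic class, whatever happens elsewhere. Say that a class has a \emph{robust heterodimensional cycle} if it contains two transitive hyperbolic sets of different indices such that, for all nearby diffeomorphisms, the unstable set of each meets the stable set of the other.

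\begin{mcorollary}\label{c.local}
For generic $f$, every homoclinic class $H(p)$ has one of the following properties.
\begin{enumerate}
\item It is hyperbolic.
\item It has a robust heterodimensional cycle.
\item It has no dominated splitting whose first bundle has dimension equal to the index of $p$, and arbitrarily small perturbations of $f$ have a homoclinic tangency associated to $p$.
\end{enumerate}
\end{mcorollary}

Let now $f$ be generic and not a limit of diffeomorphisms with a homoclinic tangency. Crovisier, Sambarino, and Yang \cite{CSY} proved that each homoclinic class has a dominated splitting
\begin{equation}\label{e.csy}
T_HM=E^s\oplus E^c_1\oplus\dots\oplus E^c_k\oplus E^u,\qquad \dim E^c_j=1,
\end{equation}
with $E^s$ contracted and $E^u$ expanded, both taken as large as possible. They showed that the smallest index in $H$ is $\dim E^s$ or $\dim E^s+1$. The second possibility does not occur.

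\begin{mcorollary}\label{c.index}
In the setting of \eqref{e.csy}, the indices of the periodic points of $H$ are exactly $\dim E^s,\dots,\dim E^s+k$. In particular, the index of every periodic orbit close enough to $H$ occurs in $H$, and the three properties of Corollary~\ref{c.zero} hold for each $E^c_j$.
\end{mcorollary}

Our results say nothing about chain classes without periodic points, and we do not prove that the classes are isolated.

The paper is organized as follows. In Section~\ref{s.setting} we assume that Theorem~\ref{t.main} fails. Then, for all nearby maps, no strong stable leaf contains two heteroclinic points of the class. Section~\ref{s.tools} contains distortion estimates. In Section~\ref{s.gap} we open a gap next to a weak periodic orbit. Unstable manifolds can be swept through this gap, so its images have disjoint projections along strong stable leaves, and a Poincar\'e series converges. In Sections~\ref{s.summable} and~\ref{s.minimal} we use this series to confine the nonhyperbolicity of a smooth perturbation to a minimal set of small complexity. In Section~\ref{s.steering} we steer orbits around that set to show that it meets each strong stable leaf at most once. A one-dimensional argument then gives a contradiction in Section~\ref{s.proofs}.

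Trapped plaques, boundary points, and the use of strong connections to create cycles come from \cite{Cr11,CP}. The gap is Smale's derived-from-Anosov surgery. The distortion arguments descend from Denjoy, Schwartz \cite{Sc}, and Sacksteder \cite{Sa}, as adapted in \cite{Ma85,PS}. The main new steps are Lemma~\ref{l.disjoint} and Proposition~\ref{p.steer}. They allow these arguments to be used although the class is not known to lie in a submanifold transverse to $E^s$.

\section{The nonhyperbolic setting}\label{s.setting}

\subsection{Standing notation}
We write $x_n$ for the $n$th iterate of $x$ and $\cO(x)$ for its orbit. For a hyperbolic periodic point $p$, the sets $W^s(p)$ and $W^u(p)$ are the invariant manifolds of $\cO(p)$. Compactness in them refers to the intrinsic topology. Continuations keep their names. The symbols $C,c$ denote positive constants that may change, and $\asymp$ means comparable up to such constants. The length of a curve is $|\gamma|$.

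\subsection{Known results}
A generic $f$ has the following properties.
\begin{itemize}
\item[(G1)] Periodic points are hyperbolic, and $H(p)$ is the chain recurrence class of $p$. Periodic orbits of equal index in $H(p)$ are homoclinically related, and the indices in $H(p)$ form an interval \cite{BC,ABCDW}.
\item[(G2)] Every ergodic measure is a weak$\ast$ limit of periodic measures whose supports converge to its support \cite{Ma82,ABC}.
\item[(G3)] Let $H(p)$ have a dominated splitting $E\oplus F$ with $\dim E$ at most the index of $p$. If $E$ is not uniformly contracted, then $H(p)$ contains periodic orbits whose largest exponent along $E$ is arbitrarily close to $0$ \cite{Wa}.
\item[(G4)] Let $p$ have index $i\ge2$ and be homoclinically related to orbits whose $i$th exponent is arbitrarily close to $0$. If $H(p)$ has no dominated splitting with first bundle of dimension $i-1$, then it contains a periodic point of index $i-1$ \cite{BCDG}.
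\item[(G5)] For each of finitely many given open properties of pairs $(g,p)$: if $(f,p)$ is a limit of pairs with the property, then it has the property. This is the usual Baire argument.
\end{itemize}

We use three perturbation results. The first two preserve smoothness.
\begin{itemize}
\item[(P1)] \cite{Ha,We} Let $z$ be a nonperiodic point of $g$ and $\cN$ a neighborhood of $g$. There is $L$ such that every small ball $B$ around $z$ contains a ball $B'$ around $z$ with the following property. Let $h$ be close to $g$ and let $x,y$ lie outside the tube $\bigcup_{j=1}^Lh^{-j}(B)$. If the forward orbit of $x$ and the backward orbit of $y$ meet $B'$, then $y$ is a forward iterate of $x$ for some $h'\in\cN$ equal to $h$ outside the tube.
\item[(P2)] \cite{BC}, see also \cite{Cr13}. Let all periodic points of $g$ be hyperbolic. Suppose that a periodic point $p$ is joined to $y$ by arbitrarily fine pseudo-orbits in a compact set $Z$. Then arbitrarily small perturbations make $W^u(p)$ pass arbitrarily close to $y$. They can be supported in any neighborhood of $Z$, and away from finitely many given periodic orbits.
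\item[(P3)] \cite{BDK} Consider a heterodimensional cycle between two saddles whose indices differ by one, one of which has a nontrivial homoclinic class. An arbitrarily small perturbation gives a robust cycle between hyperbolic sets containing these saddles.
\end{itemize}

\subsection{The standing hypothesis}
Until the end of the proof of Theorem~\ref{t.main} we assume:
\begin{quote}
$f$ is generic, $H$ has a dominated splitting $E\oplus F$, the bundle $E$ is not uniformly contracted, and every periodic point of $H$ has index at least $i=\dim E$.
\end{quote}
By (G3) and domination, $H$ contains orbits of index $i$ whose $i$th exponent is arbitrarily close to $0$. By (G4) there is a dominated splitting $E=E^s\oplus E^c$ with $\dim E^c=1$, where $E^s=0$ if $i=1$. The bundle $E^s$ is uniformly contracted, since otherwise (G3) would give an orbit of index less than $i$. We write $\chi^c$ for exponents along $E^c$.

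Fix an adapted metric \cite{Go07} and thin invariant cones on a compact neighborhood $U_0$ of $H$. Let $g$ be close to $f$. At a point $x$ whose forward orbit stays in $U_0$, the spaces $E^s_x\subset E_x$ and the strong stable leaf $W^{ss}(x)$ are determined by that forward orbit. Put
\[
a_n(x)=\big\|Dg^n\colon E_x/E^s_x\to E_{x_n}/E^s_{x_n}\big\|.
\]
This is a continuous multiplicative cocycle, and $\|Dg^n|_{E_x}\|\asymp a_n(x)$. There are constants $\lambda<1<\Lambda$, independent of $g$, with $\|Dg^{\pm1}\|\le\Lambda$ and
\[
\|Dg|_{E^s_x}\|\le\lambda\min\{1,a_1(x)\},\qquad |Dg\,v|\ge\lambda^{-1}a_1(x)|v|\quad\text{for $v$ in the $F$-cone}.
\]
An \emph{$F$-disc} is a disc of dimension $\dim F$ tangent to the $F$-cone. The usual hyperbolic time argument gives $\kappa_0>0$ with the following property. Suppose that $\kappa\le\kappa_0$ and
\begin{equation}\label{e.hyp}
a_k(x_{n-k})\ge\lambda^{3k/4}\quad\text{for }0\le k\le n.
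\end{equation}
Then the $n$th image of an $F$-disc of radius $\kappa\lambda^{n/8}$ centered at $x$ contains an $F$-disc of radius $\kappa$ centered at $x_n$, whose $k$th preimage has radius at most $\kappa\lambda^{k/8}$. If \eqref{e.hyp} holds for all $k\ge0$, then $x_n$ has an unstable $F$-disc of radius $\kappa_0$.

Fix a periodic point $p\in H$ of index $i$ with $\chi^c(p)>\frac14\log\lambda$. Let $\cC(g)$ be the chain recurrence class of $p$ for $g$. It is upper semicontinuous in $g$, even in the $C^0$ topology. By domination, heteroclinic intersections between orbits of index $i$ in $\cC(g)$ are transverse. By (G5) and (P3), there is a neighborhood $\cU$ of $f$ such that for all $g\in\cU$:
\begin{itemize}
\item[(N1)] $E$ is not uniformly contracted on $\cC(g)$;
\item[(N2)] $g$ has no cycle between $p$ and a saddle of index $i-1$.
\end{itemize}

\subsection{Strong connections}

\begin{lemma}\label{l.connection}
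Let $g$ be close enough to $f$. Then no strong stable leaf contains two distinct points $a,b$, each of which lies in $W^u(p')\cap W^s(p'')$ for some periodic points $p',p''$ homoclinically related to $p$.
\end{lemma}

\begin{proof}
Choose $p^*$ homoclinically related to $p$ with $|\chi^c(p^*)|$ much smaller than the size of $\cU$. Take $g$ so close to $f$ that this persists, and suppose that $a,b$ exist. If they lie on one orbit, then their leaf contains a periodic point, which we take as $a$. So we may assume that $b$ is not periodic and $b\notin\cO(a)$.

Take a horseshoe that contains $a,p,p^*$ and misses $b$. In it choose periodic points $p^n\to a$ whose orbits spend almost all their time near $\cO(p^*)$. The leaf $W^{ss}(p^n)$ contains a point $b^n\to b$. The inclination lemma gives points $\tilde b^n\in W^u(p)$ with $\tilde b^n\to b$. The forward orbit of $b^n$ and the backward orbit of $\tilde b^n$ do not return to a fixed neighborhood of $b$. An arbitrarily small perturbation there makes $W^u(p)$ meet $W^{ss}(p^n)$.

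Near $\cO(p^n)$ take a center coordinate that vanishes on the local strong stable and unstable manifolds. Dilating it slightly, in a tiny neighborhood of the orbit, makes $\chi^c(p^n)$ positive at a $C^1$ cost of order $|\chi^c(p^*)|$. The heteroclinic orbits from $p$ to $p^n$ and back survive. This contradicts (N2).
\end{proof}

Together with (P1), the lemma gives for $f$ itself
\begin{equation}\label{e.noss}
W^{ss}(q)\cap H=\{q\}\quad\text{for every periodic $q$ homoclinically related to $p$}.
\end{equation}

\subsection{Trapped plaques}
Fix $\eta\in(0,|\chi^c(p)|/10)$, small in terms of $\lambda$ and $\Lambda$. The precise requirement appears in Section~\ref{s.steering}.

\begin{lemma}\label{l.trapped}
There are continuous families of discs $(\cW_x)_{x\in H}$ tangent to $E$, of arbitrarily small diameter, with $f(\overline{\cW_x})\subset\cW_{f(x)}$.
\end{lemma}

\begin{proof}
The classification of central models \cite[Section 2]{Cr11} gives two possibilities. Either, for every $\eps$, the class $H$ contains an arc tangent to $E^c$ all of whose iterates are shorter than $\eps$; or each side of the central plaques contains arbitrarily thin strips trapped by $f$ or by $f^{-1}$. Since $p$ attracts along its center, thin strips cannot be trapped by $f^{-1}$. As $E^s$ is contracted, the second possibility gives the lemma.

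Suppose that $\gamma$ is an arc as in the first possibility, with $\eps$ small. Replace it by an iterate whose length is at least half the supremum. Then $a_k(x_{-k})\ge ce^{-\eta k}$ for all $x\in\gamma$ and $k\ge0$. So the points of $\gamma$ have a continuous family of unstable $F$-discs of uniform size.

Take a periodic point $q$ homoclinically related to $p$, very close to the midpoint of $\gamma$, with $\chi^c(q)$ close to $\chi^c(p)$. By a degree argument, $W^{ss}(q)$ meets the unstable disc of some $x\in\gamma$. The intersection point lies in $H$, so by \eqref{e.noss} it is $q$. Thus $x$ is backward asymptotic to $\cO(q)$. This contradicts $\chi^c(q)<-\eta$.
\end{proof}

Trapped families extend continuously to nearby maps and nearby invariant sets \cite[Section 3]{CP}. The proof of (c) below follows arguments of \cite{Cr11,YZ}.

\begin{lemma}\label{l.plaques}
There are $0<\kappa<r<\kappa_0$, with $r$ as small as we wish, a compact neighborhood $U$ of $H$, and a ball $\cV\subset\cU$ around $f$, such that every $g\in\cV$ has the following properties. Lemma~\ref{l.connection} holds and $\cC(g)\subset\operatorname{int}U$. The maximal invariant set $X$ of $U$ carries a continuous family of discs $\cW_x$ tangent to $E$, of diameter at most $r$, with $g(\overline{\cW_x})\subset\cW_{g(x)}$. Moreover:
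\begin{itemize}
\item[(a)] $\log a_1$ varies by less than $\eta/2$ on each plaque $\cW_x$, and $\cW_x\subset W^s(p)$ if $x\in W^s(p)$.
\item[(b)] A compact set $\Delta\subset W^s(p)$ meets every $F$-disc of radius $\kappa$ centered in some $g(\overline{\cW_x})$.
\item[(c)] There are finitely many $F$-discs in $W^u(p)$ such that $\cW_x$ meets the interior of one of them whenever $x\in X$ and $a_k(x_{-k})\ge\lambda^{k/2}$ for all $k\ge0$.
\end{itemize}
\end{lemma}

\begin{proof}
Item (a) holds when $r$ is small. For (b), take the plaques of a sufficiently dense finite set of homoclinic points of $p$, and shrink $U$ and $\cV$.

The hypothesis in (c) is closed in $(g,x)$ and the conclusion is open. So it suffices to find one disc for $g=f$ and a given $x\in H$. The limit set $\alpha(x)$ carries an ergodic measure with $\chi^c\ge\frac12\log\lambda$. By (G2) there are periodic points $q'\in X$, converging to some $x'\in\alpha(x)$, with $a_k(q'_{-k})\ge\lambda^{2k/3}$ for all $k$. The unstable disc of $x'$ meets $\cW_{q'}$.

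The return map of $\cW_{q'}$ contracts the strong stable leaves and acts monotonically on the interval of leaves. So the intersection point is asymptotic to a periodic point $q''\in\cW_{q'}$. By (a), \eqref{e.hyp}, and (b), the unstable disc of $q''$ meets $W^s(p)$. Hence $q''\in H$. Its index is at most $i$, so it equals $i$, and $q''$ is homoclinically related to $p$.

The unstable disc of $q''$ crosses $\cW_{x_{-n}}$ when $x_{-n}$ is close to $x'$. By the inclination lemma, so does an $F$-disc in $W^u(p)$. A small piece of its $n$th image crosses $\cW_x$.
\end{proof}

\section{Distortion tools}\label{s.tools}

In this section $g\in\cV$ is $C^\infty$, and constants may depend on $g$. Put
\[
Q_n(x)=\sum_{j=0}^na_j(x),\qquad Q(x)=\sum_{j\ge0}a_j(x).
\]
We call $x$ \emph{summable} if $Q(x)<\infty$. This is a property of the orbit of $x$.

\begin{lemma}\label{l.dist}
If the forward orbits of $x$ and $y$ stay in $U_0$, then
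\[
|\log a_n(x)-\log a_n(y)|\le C+C\sum_{j<n}d(x_j,y_j).
\]
\end{lemma}

\begin{proof}
Let $\theta_j$ be the distance between the flags $E^s\subset E$ at $x_j$ and at $y_j$. By domination, $Dg^{-1}$ contracts the flags in the cones. So $\theta_j\le\lambda'\theta_{j+1}+Cd(x_j,y_j)$ for some $\lambda'<1$, and $\sum_{j<n}\theta_j\le C+C\sum_{j<n}d(x_j,y_j)$. Finally, $\log a_1$ is a Lipschitz function of the point and the flag.
\end{proof}

In particular, summability is constant on strong stable leaves. The same recursion shows that $E^s$, and the tangent spaces to unstable $F$-discs, are H\"older continuous with an exponent depending only on $\lambda$ and $\Lambda$.

\begin{lemma}[after Schwartz]\label{l.schwartz}
There is $c_*>0$ such that the following holds for $n\le\infty$. Let $\gamma$ be a path in a plaque, starting at $z$, with $|\gamma|Q_n(z)\le c_*$. Then $a_j\asymp a_j(z)$ on $\gamma$ and $|g^j\gamma|\le Ca_j(z)|\gamma|$ for all $j\le n$.
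\end{lemma}

\begin{proof}
If the claim holds before time $j$, then $\sum_{k<j}|g^k\gamma|\le Cc_*\le1$. Lemma~\ref{l.dist} gives it at time $j$, with constants independent of $c_*$.
\end{proof}

The center multiplier of $p$ is its strictly weakest stable multiplier. So the strong stable leaves in $W^s(p)$ are the fibers of a $C^1$ submersion $\pi$ onto a finite union of lines, namely the linearizing center coordinate. Let $J$ be a curve in a plaque, uniformly transverse to $E^s$, such that $g^kJ$ lies in a fixed compact part of $W^s(p)$. Then
\begin{equation}\label{e.proj}
|\pi(g^kJ)|\asymp\int_Ja_k.
\end{equation}

\section{Gaps and a Poincar\'e series}\label{s.gap}

\subsection{Boundary points}
Suppose that a map is linear near a periodic orbit of index $i$, in charts $(s,\xi,u)$ adapted to $E^s\oplus E^c\oplus F$. After rescaling, each step has the form
\[
(s,\xi,u)\mapsto(A_js,\ \pm e^{-\chi}\xi,\ B_ju)
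\]
with $A_j$ contracting and $B_j$ expanding. A \emph{central perturbation} adds $\pm\beta(s,u)\zeta(\xi)$ to the middle coordinate at each step. Here $\beta$ is a bump function equal to $1$ near $0$. If the support of $\zeta$ is small enough compared with that of $\beta$, the $C^1$ size of the perturbation is at most $C_0\sup|\zeta'|$, where $C_0$ depends only on $f$. All our central perturbations have $|\zeta'|\le100\chi$. Fix $\chi_0$ so small that, for $\chi\le\chi_0$, this size is less than a tenth of the radius of $\cV$.

\begin{definition}
A periodic point $q\notin\cO(p)$ is a \emph{boundary point} of $g$ if it is homoclinically related to $p$, its center multiplier is positive, and one of the two closed halves into which $W^{ss}(q)$ cuts the stable manifold of the point $q$ meets $\cC(g)$ only at $q$. This is an open condition on $g$.

The map $g$ is \emph{prepared} if it is $C^\infty$, lies in the ball concentric with $\cV$ of half the radius, and is linear near the orbit of a boundary point $q$ with $|\chi^c(q)|\le\chi_0$.
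\end{definition}

\begin{lemma}\label{l.prepared}
There is a prepared map all of whose periodic points are hyperbolic.
\end{lemma}

\begin{proof}
Take $q^0\notin\cO(p)$ homoclinically related to $p$, with $|\chi^c(q^0)|\ll\chi_0$. By an arbitrarily small perturbation, make $f$ smooth and linear near $\cO(q^0)$. By \eqref{e.noss}, the class misses a neighborhood of a fundamental domain of $W^{ss}(q^0)$. This survives $C^0$-small perturbations.

Apply a central perturbation with $\zeta$ odd and of tiny support. Choose it so that $\xi=0$ becomes repelling, and two new points $\pm\xi_0$ attract the two half-axes, the center map being affine near them. We may assume that $W^u(p)$ meets the side $\xi>0$. Then $q=(0,\xi_0,0)$ is homoclinically related to $p$.

A point of the class in $\{u=0,\ 0\le\xi\le\xi_0\}$ has $s=0$, since otherwise its backward orbit enters the neighborhood above. So the class contains no other point of the new stable manifold of $q^0$, and therefore does not contain $q^0$. Hence it contains no point $(0,\xi,0)$ with $0\le\xi<\xi_0$. Thus $q$ is a boundary point. Finish with a Kupka--Smale perturbation away from $\cO(q)$.
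\end{proof}

\subsection{Images of the gap are disjoint}
Let $g$ be prepared. Orient the charts at $\cO(q)$ so that the empty half is $\xi\le0$. Let $T$ be the union over $\cO(q)$ of the boxes
\[
\{|s|\le R_s,\ -\rho\le\xi\le0,\ |u|\le R_u\},\qquad \rho\ll R_u\ll R_s.
\]
The backward orbit of each point of $\overline{T\setminus g(T)}$ passes close to a fundamental domain of the empty half. So this set is at distance greater than some $\delta_0>0$ from $\cC(g)$. An orbit that stays $\delta_0$-close to $\cC(g)$ cannot enter $T$ from outside. We take $\delta_0$ very small compared with $\rho$.

Let $D$ be a fundamental domain of $W^u(q)\setminus\cO(q)$, contained in the charts, whose closure misses $T$. Let $z\in D\cap g^{-k}\Delta$, so that $z\in\cC(g)$. Near $z$, the set $\cW_z\cap\{s=0,\ \xi\le0\}$ is a curve issuing from $z$, uniformly transverse to $E^s$. An initial piece of it is a \emph{gap arc} for $(k,z)$ if it and all its forward iterates are shorter than $\delta_0$. The forward orbit of a gap arc misses $T$ and converges to $\cO(p)$.

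\begin{lemma}\label{l.disjoint}
Let $J$ and $J'$ be gap arcs for different pairs $(k,z)$ and $(k',z')$. Then $\pi(g^kJ)$ and $\pi(g^{k'}J')$ are disjoint.
\end{lemma}

\begin{proof}
Suppose that $\pi(g^kw)=\pi(g^{k'}w')$ with $w\in J$ and $w'\in J'$. Take a small $F$-disc $D_0\subset W^u(p)$ crossing the local stable manifold of $q$, necessarily in $\xi>0$. Let $T^\sigma$ be obtained from $T$ by allowing $-\rho\le\xi\le\sigma$. Choose $\sigma>0$ so small that $T^\sigma$ misses the forward orbits of $J$ and $J'$ and the backward orbit of $D_0$. We make central perturbations supported in $T^\sigma$. They stay in $\cV$ and do not change these orbits.

For $\alpha\in[0,\rho/4]$ choose $\zeta_\alpha$, continuous in $\alpha$, with $\zeta_0=0$ and with support in $(-\rho,\sigma')$, where $\sigma'\ll\sigma$. We require $-\alpha$ to be a hyperbolic attracting fixed point of $\xi\mapsto e^{-\chi}\xi+\zeta_\alpha(\xi)$ that attracts every point to its right. Only slopes of order $\chi$ are needed. Let $q^\alpha$ be the resulting periodic point.

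The manifold $W^u(q^\alpha)$ meets the curves $\cW_z\cap\{s=0\}$ and $\cW_{z'}\cap\{s=0\}$. The intersection points move continuously from $z$ and $z'$ to beyond the ends of $J$ and $J'$. Take the largest $\alpha$ for which one of them equals $w$ or $w'$, say $w$. Then $q^\alpha$ is homoclinically related to $p$.

Suppose first that the other point equals $w'$. By Lemma~\ref{l.connection}, $g^kw=g^{k'}w'$. Say $k\ge k'$. Since the forward orbit of $w$ misses $T$, it goes from $w$ to $w'$ within the charts. Then $g^{k-k'}J$ and $J'$ are pieces of the same curve of $W^s(p)\cap\{s=0\}$ and end at the same point of $\{\xi=0\}$. So $(k,z)=(k',z')$, which is excluded.

Hence the other point lies below $w'$, that is, on the side of smaller $\xi$. The iterates of $D_0$ converge to the local unstable manifold of $\cO(q^\alpha)$. So for arbitrarily large $n$, the $n$th iterate meets $\cW_{z'}$ below the strong stable leaf of $w'$.

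Now add $\tau\zeta$, $0\le\tau\le1$, where $\zeta\ge0$ is supported in $(\sigma/2,\sigma)$ and creates a first fixed point there when $\tau=1$. The local unstable manifold of $q^\alpha$ still contains $w$. For $\tau=1$ the iterates of $D_0$ are held in $\xi>\sigma/2$ until their last few steps in the charts, while their $s$-coordinate tends to $0$. So for large $n$, the $n$th iterate meets $\cW_{z'}$ above the leaf of $w'$.

For some $\tau<1$ it therefore meets that leaf, at a point $w''$. If $n$ is large, $w''$ is so close to $w'$ that its forward orbit also misses $T^\sigma$. Now $g^kw\in W^u(q^\alpha)$ and $g^{k'}w''\in W^u(p)$ are distinct points on one strong stable leaf of $W^s(p)$. This contradicts Lemma~\ref{l.connection}.
\end{proof}

\subsection{Convergence of the series}
For a relatively compact set $\cF\subset W^u(q)\setminus\cO(q)$ put
\[
\sP_k(\cF)=\sum_{z\in\cF\cap g^{-k}\Delta}a_k(z).
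\]
This is a finite sum, by transversality.

\begin{proposition}\label{p.series}
Let $g$ be prepared and let $\cF\subset W^u(q)\setminus\cO(q)$ be a finite union of compact $F$-discs. Then $\sum_k\sP_k(\cF)<\infty$. Moreover, there are numbers $b_j$ with $\sum_jb_j<\infty$ such that $a_j(z)\le b_j$ for every $z\in\cF$ that lies in a plaque.
\end{proposition}

\begin{proof}
Let $z\in\cF$ lie in a plaque. Call $k$ a \emph{record} if $a_k(z)\lambda^{-k/2}\ge a_j(z)\lambda^{-j/2}$ for all $j\le k$. Then \eqref{e.hyp} holds at time $k$. Let $\cF'$ be slightly larger than $\cF$. For each record $k$ larger than some $k_0$, Lemma~\ref{l.plaques}(b) gives $z'\in\cF'\cap g^{-k}\Delta$ with
\begin{equation}\label{e.record}
d(z_j,z'_j)\le\kappa\lambda^{(k-j)/8}\quad\text{for }0\le j\le k.
\end{equation}
By Lemma~\ref{l.dist}, $a_k(z)\asymp a_k(z')$. Comparing $a_j(z)$ with the last record before $j$, we get
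\begin{equation}\label{e.conv}
a_j(z)\le C\lambda^{j/2}+C\sum_{k\le j}\lambda^{(j-k)/2}\sP_k(\cF').
\end{equation}
Any such $\cF'$ is covered by finitely many iterates of $D$. So it suffices to bound
\[
S_n=1+\sum_{k\le n}\sP_k(D).
\]

By \eqref{e.conv}, we have $Q_n(z)\le CS_n$ for $z\in D\cap\cC(g)$; a bounded shift of time only changes $C$. For $z\in D\cap g^{-k}\Delta$ and $n\ge k$, let $J_{z,n}$ be the initial arc at $z$ of length $c/S_n$. For small $c$, Lemma~\ref{l.schwartz} shows that it is a gap arc. By \eqref{e.proj},
\[
\sum_{k\le n}\ \sum_{z\in D\cap g^{-k}\Delta}|\pi(g^kJ_{z,n})|\asymp\frac{S_n-1}{S_n}.
\]
Each term is at most $|\pi(g^kJ_{z,k})|$. By Lemma~\ref{l.disjoint}, these are the lengths of disjoint intervals in a bounded set, so they have a finite sum. If $S_n\to\infty$, then each term tends to $0$, and by dominated convergence so does the left side. The right side tends to $1$. Hence $S_n$ is bounded.
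\end{proof}

\section{Summable points}\label{s.summable}

Let $g$ be prepared. A point is \emph{captured} if its forward orbit is asymptotic to the orbit of an interior point of an $F$-disc in $W^u(q)\setminus\cO(q)$.

\begin{lemma}\label{l.capture}
Let $m$ be large enough. Suppose that $x\in X$ satisfies
\[
a_m(x)\le e^{-2\eta m}\qquad\text{and}\qquad a_k(x_{-k})\lambda^{-k/2}\to\infty .
\]
Then $x$ is summable and captured. In particular, this holds for every point of $W^u(p)\cap X$.
\end{lemma}

\begin{proof}
Let $t\in[0,m]$ maximize $a_t(x)e^{\eta t}$. Then $m-t\ge cm$, and $a_j(x_t)\le e^{-\eta j}$ for $j\le m-t$. Let $k\ge0$ minimize $a_k(x_{t-k})\lambda^{-k/2}$, and put $x'=x_{t-k}$. Then $x'$ satisfies the hypothesis of Lemma~\ref{l.plaques}(c). Also $a_j(x')\le e^{-\eta j}$ for $j\le n$, where $n=m-t+k\ge cm$.

By the inclination lemma, the discs in Lemma~\ref{l.plaques}(c) can be replaced by finitely many discs in $W^u(q)\setminus\cO(q)$. Let $z\in\cW_{x'}$ lie on one of them. Join $z$ to $x'$ by a path $\gamma\subset\cW_{x'}$ of bounded length. By Lemma~\ref{l.plaques}(a), $|g^j\gamma|\le Ce^{-\eta j/2}$ for $j\le n$. So Lemma~\ref{l.dist} gives $|g^n\gamma|\le Ca_n(z)$. By Proposition~\ref{p.series},
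\[
|g^n\gamma|\,Q(z_n)\le C\sum_{j\ge n}b_j.
\]
For large $m$ this is less than $c_*$. Now apply Lemma~\ref{l.schwartz} to $g^n\gamma$.

For a point of $W^u(p)\cap X$, apply the result to a far backward iterate.
\end{proof}

\begin{lemma}\label{l.open}
Let $x\in X$ be summable. Suppose that $F$-discs of $W^u(q)\setminus\cO(q)$ cross $\cW_x$ arbitrarily close to $x$. Then every point of $X$ near $x$ is summable.
\end{lemma}

\begin{proof}
Fix such a disc $\cF$ whose crossing point $z$ is joined to $x$ by a path $\gamma\subset\cW_x$ with $|\gamma|Q(x)\le c_*$. By Lemma~\ref{l.schwartz}, $|g^n\gamma|\le Ca_n(z)$ for all $n$. Take the numbers $b_j$ of $\cF$, and fix $n$ with $2C\sum_{j\ge n}b_j\le c_*$.

If $y\in X$ is close to $x$, then $\cW_y$ contains a path $\gamma'$ from a point $z'\in\cF$ to $y$ with $|g^n\gamma'|\le2Ca_n(z')$. Thus $|g^n\gamma'|Q(z'_n)\le c_*$, and $y$ is summable by Lemma~\ref{l.schwartz}.
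\end{proof}

\section{An accessible minimal set}\label{s.minimal}

\begin{proposition}\label{p.minimal}
There are a prepared map $g$, a compact set $V\subset U\setminus\cO(p)$, a compact $F$-disc $\Sigma\subset W^u(q)\setminus\cO(q)$, and an infinite minimal set $K\subset V$, with the following properties. Here $Y$ is the set of points whose forward orbit stays in $V$.
\begin{enumerate}
\item No point of $K$ is summable.
\item Along any orbit segment of length $n$ in $V$, vectors in the $F$-cone are expanded by at least $c\lambda^{-n/2}$.
\item Every point of $K$ is a limit of points $g^{j_n}(z^n)$, where $z^n\in\Sigma$ stays in $V$ for $j_n+l_n$ iterates, and $j_n,l_n\to\infty$.
\item $Y$ is covered by at most $Ce^{5\eta n}$ sets whose first $n$ iterates have diameter at most $5r$.
\end{enumerate}
\end{proposition}

\begin{proof}
Start with the map $g$ of Lemma~\ref{l.prepared}. By (N1), $\cC(g)$ carries an ergodic measure $\mu$ with $\chi^c(\mu)\ge0$. Let $N$ be its support. By Atkinson's recurrence theorem \cite{At}, $\mu$-almost no point is summable. Fix a large $m$ as in Lemma~\ref{l.capture}, and put
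\[
W=\{x\in\cC(g):a_m(x)\ge e^{-2\eta m}\}.
\]
That lemma gives $N\subset W$. Also $W$ misses $\cO(p)$. Let $\Gamma$ be the set of points joined to $N$ by arbitrarily fine pseudo-orbits in $W$. It is compact and forward invariant, and it contains $N$.

\smallskip\noindent\emph{Step 1: after a perturbation away from $\Gamma$, some $y\in\Gamma$ is captured.}
For $\delta>0$, take pseudo-orbits in $\cC(g)$ from $p$ to $\Gamma$. Stop them just before they first enter the $\delta$-neighborhood of $\Gamma$, and mark their last point outside $W$. As the jumps tend to $0$, the marked points accumulate at some $y^\delta$. Let $y^0$ be a limit point of $y^\delta$ as $\delta\to0$. Then
\[
a_m(y^0)\le e^{-2\eta m}\qquad\text{and}\qquad g(y^0)\in\Gamma.
\]
If the backward orbit of $y^0$ stays in $W$, then $y=g(y^0)$ is captured by Lemma~\ref{l.capture}.

Otherwise, let $z$ be the last point of $\cO(y^0)$ outside $\Gamma$, and put $y=g(z)$. The point $z$ is not periodic, and its backward orbit misses $\Gamma$. Take a tube for (P1) at $z$ whose closure misses $\Gamma\cup\cO(p)\cup\cO(q)$. For small $\delta$, the corresponding iterate of $y^\delta$ lies in $B'$. It is reached from $p$ by arbitrarily fine pseudo-orbits in a compact set disjoint from $\Gamma$.

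By (P2), an arbitrarily small perturbation away from $\Gamma\cup\cO(p)\cup\cO(q)$ makes $W^u(p)$ enter $B'$. By (P1), a further small perturbation gives $y\in W^u(p)$. The new map, still called $g$, is prepared. Unstable discs of $N$ meet $\Delta$, so $y\in\cC(g)$. By Lemma~\ref{l.capture}, $y$ is captured.

\smallskip\noindent\emph{Step 2: the accessible set is not contracting.}
Let $V$ be a small compact neighborhood of $\Gamma$ on which the map was not changed. Then
\begin{equation}\label{e.weak}
a_n\ge ce^{-3\eta n}\quad\text{on }Y,
\end{equation}
and (2) holds. Choose $\Sigma$ with an interior point $z^*$ whose forward orbit lies in $\operatorname{int}V$ and is asymptotic to the orbit of $y$. Let $A$ be the set of all limits as in (3). It is compact and invariant, and it contains $\omega(z^*)$.

Suppose that $E$ is uniformly contracted on $A$, so that $A$ is hyperbolic. Take a small neighborhood $A'$ of $A$ in which hyperbolicity and shadowing hold. There is $L$ such that $g^j(z)$ is deep inside $A'$ whenever $z\in\Sigma$ stays in $V$ for $j+L$ iterates and $j\ge L$.

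Consider a very fine pseudo-orbit that follows $z^*$ for a long time, continues in $\Gamma$, and ends with the forward orbit of a nonsummable point of $N$. Suppose that it lies in $A'$ from time $L$ to time $n$. Then it is shadowed up to time $n$ by an orbit starting on $\Sigma$. By continuity, this orbit follows it for $L+1$ more steps, and so stays in $V$. Hence the pseudo-orbit is still in $A'$ at time $n+1$. By induction it never leaves $A'$. So its final point is summable, a contradiction.

\smallskip\noindent\emph{Step 3: the set $K$.}
Let $K\subset A$ be minimal among the compact invariant sets on which $E$ is not uniformly contracted. It is the support of an ergodic measure with $\chi^c\ge0$. So nonsummable points are dense in $K$. By (2), every point of $A$ is a limit of centers of $F$-discs of uniform size in $W^u(q)\setminus\cO(q)$. Lemma~\ref{l.open} now gives (1). In particular, $E$ is contracted on no nonempty invariant compact subset of $K$. So $K$ is a minimal set.

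If $K$ were a periodic orbit, it would be hyperbolic of index $i-1$, and its unstable manifold would meet $W^s(p)$ transversely. It is accumulated by $W^u(p)$, so it is not a source, and some point of $W^s(K)\setminus K$ is accumulated by $W^u(p)$. Then (P1) would contradict (N2). So $K$ is infinite.

\smallskip\noindent\emph{Step 4: the covering estimate.}
Let $x$ have its whole orbit in $V$. By \eqref{e.weak}, the hypothesis of Lemma~\ref{l.plaques}(c) holds at some $x_{-k}$ with $k$ bounded. So $\cW_x$ contains a point $z$ of a fixed finite union of $F$-discs in $W^u(q)\setminus\cO(q)$. By Lemma~\ref{l.plaques}(a), the records of $z$ have bounded gaps.

Given $n$, take a record $k\in[n,n+C]$. The point $z'$ in \eqref{e.record} follows $x$ within $2r$ for $n$ steps, and $a_k(z')\ge ce^{-4\eta n}$. By Proposition~\ref{p.series}, there are at most $Ce^{4\eta n}$ such points $z'$. This proves (4), with $4\eta$ and $4r$, for the maximal invariant set of $V$. Orbits in $Y$ approach that set uniformly. Cutting them into long blocks of fixed length gives (4).
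\end{proof}

\section{Steering orbits around the minimal set}\label{s.steering}

From now on $g,V,Y,\Sigma,K$ are given by Proposition~\ref{p.minimal}. Each $x\in K$ has an unstable $F$-disc $W^u_\loc(x)$ of uniform size, contracted in the past at rate $\lambda^{1/2}$. By Lemma~\ref{l.plaques}(b) and backward iteration, for every $\delta>0$ there is a compact set $\Delta_\delta\subset W^s(p)$ such that
\begin{equation}\label{e.dense}
W^u_\loc(x)\cap B(x,\delta)\cap\Delta_\delta\neq\emptyset\quad\text{for all }x\in K.
\end{equation}
In particular, $K\subset\cC(g)$.

\begin{proposition}\label{p.steer}
No strong stable leaf contains two points of $K$.
\end{proposition}

Suppose that $x\ne y$ in $K$ lie on one leaf. We will translate the pair $(x_t,y_t)$ in the unstable direction, by a distance comparable to $d(x_t,y_t)$, to a place not visited by $Y$. There we connect both points to $W^u(q)$ and $W^s(p)$. Such places are easy to find at a fixed scale. We carry them to smaller scales in stages, each short enough for $g$ to be almost linear.

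In this section a constant is \emph{universal} if it depends only on $\lambda$ and $\Lambda$. We assume that $\eta$ was chosen small compared with all the universal constants below.

\begin{lemma}\label{l.select}
There is a universal $C_1$ with the following property. Fix $C'$, and let $\ell$ be small enough. Let $\gamma$ be a nearly straight curve of length $\ell$ near $K$, tangent to the $F$-cone, and put $\rho=\ell^{1+C_1\eta}$. Then the $10\rho$-neighborhood of $Y$, together with any $C'|\log\rho|$ sets of diameter at most $C'\rho$, covers less than a tenth of $\gamma$.
\end{lemma}

\begin{proof}
Apply Proposition~\ref{p.minimal}(4) with $\lambda^{n/2}\asymp\rho$. Take two points of $Y$ in the same covering set, both within $10\rho$ of $\gamma$. If their distance is much larger than $\rho$, then their difference lies in a slightly enlarged $F$-cone. Then Proposition~\ref{p.minimal}(2) bounds the distance by $C\lambda^{n/2}$. So the neighborhood of $Y$ covers a length at most $C\rho\,e^{5\eta n}\le C\rho^{1-10\eta/|\log\lambda|}$ of $\gamma$. For suitable $C_1$ this is much less than $\ell$, and so is the length covered by the other sets.
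\end{proof}

\begin{proof}[Proof of Proposition~\ref{p.steer}]
Fix a small $\eps>0$. Let $\Sigma^-$ be the closure of the backward orbit of $\Sigma$. It is disjoint from $K$, since $K$ contains no periodic point.

\smallskip\noindent\emph{Step 1: stages.}
A stage consists of a time $t$, numbers $\rho<\delta$, a point $u$, and a map $h=\phi\circ g$. Its \emph{ball} is $B(u,\rho)$. The diffeomorphism $\phi$ is supported in the balls of the earlier stages. We require:
\begin{itemize}
\item[(S1)] $u\in W^u_\loc(x_t)\cap B(x_t,\delta)$, and the forward $h$-orbit of $u$ converges to $\cO(p)$;
\item[(S2)] $u$ is at distance more than $10\rho$ from $Y$, from its other forward $h$-iterates, and from its other backward $g$-iterates.
\end{itemize}
For the first stage, fix a small $\delta\ll d(K,\Sigma^-)$. Take a very large time $t=n$, put $h=g$, and choose $u$ by \eqref{e.dense}. The compact set $\Delta_\delta$ misses $Y$, and its points near $K$ are wandering within $W^s(p)$. So (S2) holds with some $\rho$ independent of $n$.

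Given a stage, put $L=|\log\delta|$. Let $c_1$ be a small universal constant, and take an integer $m\in[c_1L,3c_1L]$. Put
\[
t'=t-m,\qquad \delta'=\delta(m):=2\delta\,\|Dg^{-m}|_{F(x_t)}\|.
\]
By H\"older continuity, the derivative of $g^{-m}$ along $W^u_\loc(x_t)\cap B(x_t,2\delta)$ varies by much less than $\Lambda^{-m}$. So $g^{-m}$ sends the $\eps\rho$-disc around $u$ into $B(x_{t'},\delta')$. Its image contains a nearly straight curve $\gamma$ of length $\ell=\eps\rho\delta'/(2\delta)$. Put $\rho'=\ell^{1+C_1\eta}$.

We choose $u'\in\gamma$ as follows. Exclude the points $w\in\gamma$ within $10\rho'$ of one of these:
\begin{itemize}
\item the set $Y$;
\item the forward $h$-orbit of $u$, which has $O(L)$ points near $K$;
\item an iterate $g^jw$ with $j\ne0$ and $-C|\log\rho'|\le j\le m$.
\end{itemize}
In the last case only large $|j|$ can occur, because $K$ has no periodic point. Then $g^j$ expands the chords of $\gamma$ by at least $2$ or contracts them by at least $2$. So each $j$ excludes a set of diameter $O(\rho')$. By Lemma~\ref{l.select}, some $u'$ remains. Its earlier iterates are within $\rho'$ of $K\subset Y$.

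Compose $h$ with a diffeomorphism supported in $B(u,\rho)$, of $C^1$ size $O(\eps)$, that sends $g^m(u')$ to $u$. This gives the next stage. The radii decrease faster than geometrically. So the backward orbits of all later centers, and their orbit segments up to the jump at $u$, stay within $\rho$ of the backward orbit of $u$. By (S2) they do not enter $B(u,\rho)$ before that jump, and all the balls are disjoint.

We have $L'\ge(1+c_2)L$ with $c_2$ universal. For $\omega=\log(\delta/\rho)$ we have
\[
\omega'\le(1+C_1\eta)\omega+C_1\eta L'+O(1).
\]
So after a number of stages independent of $n$, and from then on,
\begin{equation}\label{e.rho}
\rho\ge\delta^{1+C_2\eta}\qquad\text{with $C_2$ universal}.
\end{equation}

\smallskip\noindent\emph{Step 2: when to stop.}
Put $d_t=d(x_t,y_t)$, which tends to $0$. If $\delta(m)>d_{t-m}$ for all $m\in[c_1L,3c_1L]$, continue with the smallest $m$. Otherwise make a last stage with the first $m$ such that $\delta(m)\le d_{t-m}$.

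In the first case, submultiplicativity of norms and $L'\le\frac32L$ show that the smallest $m$ of the next stage again satisfies the strict inequality. Both $\delta(m)$ and $d_{t-m}$ change by bounded factors when $m$ increases by one. Hence $\delta\asymp d_t$ at the last stage. If $n$ is large, the number of stages is large, so \eqref{e.rho} holds. The process stops before $t$ reaches $0$, because $\delta$ decreases exponentially in $n-t$.

\smallskip\noindent\emph{Step 3: the last stage.}
Drop the primes for the last stage. In a chart at $x_t$, put $v=y_t-x_t$. By \eqref{e.rho}, the earlier balls are at distance at least $\delta^{1-c_3}$ from $K$, with $c_3$ universal. So $h=g$ on the first $c_4L$ iterates of $B(x_t,C\delta)$, with $c_4$ universal. In this ball the strong stable direction of $h$, and the direction of $v$, therefore differ from $E^s(x_t)$ by at most a universal power of $\delta$. The tangent spaces of $W^u_\loc(x_t)$ and $W^u_\loc(y_t)$ are equally close to each other there. So there are a universal $\theta>0$, smaller than the H\"older exponent, and points
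\[
w\in W^{ss}_h(u),\qquad\tilde w\in W^u_\loc(y_t),
\]
both within $\delta^{1+\theta}$ of $u+v$.

Choose $m_0$ with $\Lambda^{4m_0}\asymp\delta^{-\theta}$. When selecting $u$ on the last curve $\gamma$, we impose two more conditions:
\begin{itemize}
\item $u+v$ is more than $10\rho$ away from $Y$, and from all forward $h$-iterates and backward $g$-iterates of $u$;
\item $g^j(u+v)$ is more than $10\rho$ away from $u$ and from $u+v$, for $0<|j|\le m_0$.
\end{itemize}
For $|j|\le m_0$, the map $g^j$ acts on chords of $\gamma+v$ almost as on chords of $\gamma$. So these conditions exclude sets of the same kind as before. Lemma~\ref{l.select}, applied to $\gamma$ and $\gamma+v$, allows the choice.

We claim that the forward $h$-orbit of $w$ and the backward $g$-orbit of $\tilde w$ do not return to $B(u,2\rho)\cup B(u+v,2\rho)$. For $|j|\le m_0$, their $j$th points are within $\delta^{1+\theta/2}$ of $g^j(u+v)$. For $j>m_0$, the point $h^jw$ is within $C\lambda^{m_0}\delta$ of $h^ju$. For $j<-m_0$, the point $g^j\tilde w$ is within $C\lambda^{m_0/2}\delta$ of $K$. By \eqref{e.rho} and the choice of $\eta$, all three errors are much smaller than $\rho$. This proves the claim. The backward orbit of $\tilde w$ also misses the earlier balls, since it stays within $C\delta$ of $K$.

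\smallskip\noindent\emph{Step 4: the contradiction.}
By Proposition~\ref{p.minimal}(2) and (3), there are points of $W^u(q)$ converging to $u$, and others converging to $\tilde w$, whose backward orbits accumulate only on $Y$, on $\Sigma^-$, and on the backward orbits of $u$ and $\tilde w$. So these backward orbits miss all the balls.

Compose $h$ with two diffeomorphisms, supported in $B(u,\rho)$ and $B(u+v,\rho)$, that send two such points to $u$ and $w$. They move points by $O(\delta^{1+\theta})\ll\eps\rho$. The resulting map is $O(\eps)$-close to $g$. So it lies in $\cV$, and $q$ is still homoclinically related to $p$. For this map, $u$ and $w$ are distinct points of $W^u(q)\cap W^s(p)$ on one strong stable leaf. This contradicts Lemma~\ref{l.connection}.
\end{proof}

\section{Proofs of the main results}\label{s.proofs}

\subsection{Proof of Theorem~\ref{t.main}}
We find a summable point in $K$. This contradicts Proposition~\ref{p.minimal}(1), and hence the standing hypothesis.

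\begin{lemma}\label{l.cantor}
The set $K$ is totally disconnected.
\end{lemma}

\begin{proof}
Minimal sets of continuum-wise expansive homeomorphisms are totally disconnected \cite{Ka}. So otherwise $K$ contains a nontrivial continuum all of whose iterates are very small. On $K$, the bundle $E^s$ is contracted and $F$ is expanded. Hence any two points of the continuum differ by a vector close to $E^c$. It is therefore an arc transverse to $E^s$, contained in the plaque of each of its points.

Near an interior point of the arc, an $F$-disc of $W^u(q)\setminus\cO(q)$ crosses this plaque. The crossing point is summable by Proposition~\ref{p.series}, and it lies on the strong stable leaf of a point of the arc. So that point of $K$ is summable, which is impossible.
\end{proof}

\begin{lemma}\label{l.order}
Let $x,x'\in K$, $w\in W^u_\loc(x)$, and $w'\in W^u_\loc(x')$ be sufficiently close to each other. If $w'-w$ is a nonzero vector in the $E$-cone, then its angle with $E^s$ is bounded below.
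\end{lemma}

\begin{proof}
Otherwise, the backward iterates of the segment from $w$ to $w'$ stay in the $E^s$-cone and grow. Stop when they reach a fixed small length. As the four points get closer, the stopping time tends to infinity and the endpoints approach $K$. In the limit we get a nontrivial curve in a strong stable leaf with both ends in $K$. This contradicts Proposition~\ref{p.steer}.
\end{proof}

Take a nonempty open and closed set $K'\subset K$ of small diameter, and an adapted chart $(s,\xi,u)$ around it. The local unstable discs of the points of $K'$ are graphs over $u$. By Lemma~\ref{l.order}, any two of them coincide or are strictly ordered by $\xi$. Let $x\in K'$ have the highest disc. We show that $x$ is summable.

Fix $\delta\ll d(K',K\setminus K')$. For each $j\ge0$, use \eqref{e.dense} to choose $w^j\in W^u_\loc(x_j)\cap\Delta_\delta$ within $\delta$ of $x_j$. Put $z^j=g^{-j}(w^j)\in W^u_\loc(x)$. By Lemma~\ref{l.dist}, $a_k(z^j)\asymp a_k(x)$ for $k\le j$. In $\cW_{z^j}$ fix a curve issuing from $z^j$, nearly tangent to the center, along which $\xi$ increases. For $n\ge j$, let $J_{j,n}$ be its initial arc of length $c/Q_n(x)$. If $c$ is small, Lemma~\ref{l.schwartz} shows that its first $j$ iterates are shorter than $\delta$. By \eqref{e.proj}, the interval $I_{j,n}=\pi(g^jJ_{j,n})$ satisfies
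\begin{equation}\label{e.last}
|I_{j,n}|\asymp a_j(x)/Q_n(x).
\end{equation}

Split the indices $j$ into finitely many classes. In each class, the points $w^j$ lie in one disc of $W^s(p)$ of diameter $\delta$, and the intervals $I_{j,j}$ issue from $\pi(w^j)$ in the same direction. We claim that the intervals $I_{j,j}$ of one class are pairwise disjoint.

If not, there are $j\ne l$ in one class such that $w^l$ lies on the local strong stable leaf of $g^j(b)$, for some $b\in J_{j,j}$. Iterate backward and apply Lemma~\ref{l.order} at each step. By induction on $k\le j$,
\[
d(g^{-k}w^l,g^{-k}w^j)\le C|g^{j-k}J_{j,j}|\le C\delta.
\]
So $x_{l-j}$ is within $C\delta$ of $x$, and it belongs to $K'$. Its unstable disc meets the local strong stable leaf of $b$. Hence that disc is not lower than the disc of $x$. By the choice of $x$, the two discs coincide. Then $x$ and $x_{l-j}$ are backward asymptotic, so $K$ contains a periodic point. This proves the claim.

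Thus $\sum_j|I_{j,j}|<\infty$. Suppose that $Q_n(x)\to\infty$. Then $|I_{j,n}|\to0$ for each $j$, and dominated convergence gives $\sum_{j\le n}|I_{j,n}|\to0$. But by \eqref{e.last} this sum is bounded below. So $x$ is summable, and Theorem~\ref{t.main} is proved. \qed

\subsection{Proofs of the corollaries}
If a homoclinic class of a generic $f$ contains two consecutive indices, then by (P1), (P3), and (G5) it has a robust heterodimensional cycle between these indices. We use this fact twice.

\begin{proof}[Proof of Corollary~\ref{c.zero}]
Assume (1). Then $E'\oplus E^c$ is not uniformly contracted and $E^c\oplus F$ is not uniformly expanded. Theorem~\ref{t.main}, applied to $f$ and to $f^{-1}$, gives an index at most $\dim E'$ and an index at least $\dim E'+1$. By (G1), we get (2).

Under (2), periodic points of these two indices lie robustly in one chain class. By \cite{BBD}, for an open and dense set of such maps, this class contains a compact invariant set of positive entropy, with a dominated line bundle in the position of $E^c$, along which every point has exponent zero. By (G5), this gives (3). Clearly (3) implies (1).
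\end{proof}

\begin{proof}[Proof of Corollary~\ref{c.local}]
If $H(p)$ has no dominated splitting at the index of $p$, then (3) holds by Gourmelon's theorem \cite{Go10}. Otherwise let $E\oplus F$ be this splitting. If it is not hyperbolic, Theorem~\ref{t.main} for $f$ or $f^{-1}$ gives a second index in $H(p)$. By (G1) there are two consecutive indices, and (2) follows.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{c.index}]
We may assume $k\ge1$. By maximality, $E^s\oplus E^c_1$ is not uniformly contracted and $E^c_k\oplus E^u$ is not uniformly expanded. Theorem~\ref{t.main} gives the indices $\dim E^s$ and $\dim E^s+k$, and (G1) gives those in between. No other index occurs in or near $H$, since $E^s$ and $E^u$ are uniform. The last assertion follows from Corollary~\ref{c.zero}.
\end{proof}

\end{document}
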